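\documentclass{amsproc}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\Sing{\mathbf{S}}
\newcommand\PP{\mathbf{P}}
\newcommand\HH{\mathcal{H}}

\begin{document}

\title[Iterated Monodromy Groups and Infinite Post-Singular Sets]{Iterated Monodromy Groups of Maps with Infinite Post-Singular Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reinke proved that for a post-singularly finite entire function, amenability passes from the monodromy group to the iterated monodromy group. We extend this to all strongly non-recurrent meromorphic functions, whose post-singular sets may be uncountable and unbounded. For arbitrary meromorphic functions we give a necessary and sufficient criterion for amenability in terms of small loops. Some hypothesis is needed: we construct exponential maps and sine maps whose iterated monodromy groups contain non-abelian free groups.
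\end{abstract}

\maketitle

\section{Introduction}

Iterated monodromy groups \cite{Nek} are a rich source of amenable groups. They are amenable for post-critically finite polynomials \cite{BV,BKN}, and for sub-hyperbolic rational maps whose Julia set is not the sphere \cite{MNZ}. For transcendental maps, the action on the first level of the tree of preimages can already generate a non-amenable group. Reinke showed that this is the only obstruction if the map is entire and post-singularly finite \cite[Theorem~1.2]{Rei}, building on \cite{Reiexp,Reigroup}.

In this paper we ask how far the finiteness assumption can be removed. Let $f$ be a transcendental meromorphic function or a rational map of degree at least two, and let $\PP$ be its closed post-singular set. Every component of $\hat\C\setminus\PP$ has an iterated monodromy group, which need not be finitely generated, and a monodromy group, which is its quotient acting on the first level. The monodromy groups are subgroups of the classical monodromy group of $f$. We begin with a positive result.

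\begin{theorem}[Amenability of IMGs]\label{thm:main}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $f$ is strongly non-recurrent;
\item[(b)] $\PP$ is a decreasing intersection of closed forward invariant sets, each with finitely many connected components.
\end{enumerate}
Then the iterated monodromy groups of $f$ are all amenable if and only if its monodromy groups are all amenable.
\end{theorem}

Strong non-recurrence is defined in Section~5, following Rempe and van Strien \cite{RvS}. A map with finitely many singular values has this property in each of the following cases:
\begin{itemize}
\item $\PP\cap\C$ is bounded or $f$ is rational, and no critical point in the Julia set is recurrent;
\item $\PP\cap\C$ is discrete, as for post-singularly finite maps or maps whose singular values escape;
\item $f(z)=\lambda e^z$, and $0$ is not a recurrent point of the Julia set.
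\end{itemize}
Hyperbolic entire functions with infinitely many singular values are covered as well. Parabolic cycles are allowed, and the Julia set may be the whole sphere. Condition (b) includes some recurrent maps, such as the Feigenbaum polynomial.

The same method gives a criterion that applies to every $f$. The \emph{local groups} of an open set consist of the elements represented by loops in that set. The \emph{extended monodromy group} records the action on the first level together with the action below all but finitely many first-level vertices; see Section~2.

\begin{theorem}[Local criterion]\label{thm:local}
The iterated monodromy groups of $f$ are all amenable if and only if the extended monodromy groups are all amenable and every point of $\PP$ has a neighborhood whose local groups are amenable. If $f$ is rational or $\PP\cap\C$ is bounded, the word ``extended'' can be omitted.
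\end{theorem}

One might hope that Theorem~\ref{thm:main} holds for all entire functions with finitely many singular values. This is false.

\begin{theorem}[Free subgroups]\label{thm:free}
Each of the families $\lambda e^z$ and $\lambda\sin z$ contains a map for which $\hat\C\setminus\PP$ is connected and the iterated monodromy group contains a non-abelian free group. In the sine family, $\PP\cap\C$ can be taken to be bounded.
\end{theorem}

The classical monodromy groups of these maps are infinite cyclic and infinite dihedral. So non-recurrence cannot be dropped from the first or the third case above. One intermediate case remains open: we do not decide whether condition (N2) of Definition~\ref{def:nr}, which is automatic when $\PP\cap\C$ is bounded, can be removed.

The proof in \cite{Rei} uses a finite automaton of bounded activity, which is not available for infinite $\PP$. Instead we minimize the Dirichlet energy of unit sections of flat Hilbert bundles over $\hat\C\setminus\PP$. Taking the tensor product over all preimages does not increase the energy, by conformal invariance. After many such steps a section looks Gaussian, and a Gaussian section can only be stationary if it is constant. Infinite tensor products were used to prove amenability in \cite{JM,JNS}. The idea of making a quantity vanish by self-similarity goes back to \cite{BV}, and $\ell^2$-energy estimates are central to \cite{MNZ}.

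\emph{Structure of the Paper.} Section~2 defines the groups and collects estimates for inverse branches. Section~3 introduces the sections, which we call fields, and their push-forwards. Section~4 contains the energy argument. In Section~5 we show that the relevant local groups of non-recurrent maps are solvable, and we prove Theorems~\ref{thm:main} and~\ref{thm:local}. The Appendix contains the proof of Theorem~\ref{thm:free}.

\emph{Convention.} For a round disc $D\subset\C$, we write $sD$ for the concentric disc with $s$ times the radius. Loops are piecewise smooth. Hilbert spaces are real, and $\|\nabla\xi\|^2=\|\partial_1\xi\|^2+\|\partial_2\xi\|^2$ for a Hilbert space valued function $\xi$ on a planar domain. The trivial group counts as cyclic.

\section{Iterated monodromy groups and local groups}

The singular set $\Sing\subset\hat\C$ is the closure of the set of critical and asymptotic values of $f$. A set $Q$ is \emph{forward invariant} if $f(z)\in Q$ whenever $z\in Q$ and $f(z)$ is defined. The post-singular set $\PP$ is the smallest closed forward invariant set that contains $\Sing$ and, if $f$ is transcendental, $\infty$. All iterates of $f$ are coverings over $\hat\C\setminus\PP$.

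We use the following facts on the Fatou set $F(f)$ and the Julia set $J(f)$; see \cite[Sections~3 and~4]{Ber}. The Julia set is perfect, and repelling periodic points are dense in it. A periodic Fatou component is attracting, parabolic, a Baker domain, or a rotation domain (a Siegel disc or Herman ring). Only in a rotation domain can the iterates have a non-constant limit function, and the boundary of a rotation domain lies in $\PP$. If $\Sing$ is finite, there are no wandering domains and no Baker domains.

\begin{definition}[Monodromy groups]
An open set $M\subset\hat\C\setminus\PP$ is \emph{admissible} if $f^{-1}(M)\subset M$. For $t\in M$, the group $\pi_1(M,t)$ acts by path lifting on the tree $T_t=\bigsqcup_{n\ge0}f^{-n}(t)$. Let $G_t(M)\subset\Aut(T_t)$ be its image, and let $\Mon_t(M)$ be the permutation group induced on $f^{-1}(t)$.

Let $R_t(M)$ be the normal subgroup of those elements of $G_t(M)$ that fix every $x\in f^{-1}(t)$ and act trivially on the subtree $T_x$ for all but finitely many such $x$. Put $\Mon^+_t(M)=G_t(M)/R_t(M)$.

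For $M=\hat\C\setminus\PP$, the groups $G_t$, $\Mon_t$ and $\Mon_t^+$ are the \emph{iterated monodromy groups}, the \emph{monodromy groups} and the \emph{extended monodromy groups} of $f$. The \emph{local groups} of an open set $V\subset\hat\C$ are the images of $\pi_1(V\setminus\PP,t)$ in $G_t$, for $t\in V\setminus\PP$.
\end{definition}

Making $M$ smaller replaces $G_t$, $\Mon_t$ and $\Mon_t^+$ by subgroups. Near punctures we will need local groups of immersed discs.

\begin{definition}[Finite area pair]
A \emph{finite area pair} $(M,\Omega)$ consists of an open set $\Omega\subset\C$ that omits at least two points of $\C$, and an admissible set $M\subset\Omega$ of finite area in the hyperbolic metric $\rho(z)|dz|$ of $\Omega$. The metric is defined componentwise.

For $z\in M$ and $\delta>0$, consider the loops in $M$ at $z$ whose lift to the universal cover of $\Omega$ is closed and stays at distance less than $\delta$ from its starting point. They represent a subgroup $\Lambda_z(\delta)\subset G_z(M)$.
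\end{definition}

Until the end of Section~4 we fix a finite area pair $(M,\Omega)$ and omit $M$ from the notation for the groups. For $z\in M$ put
\[
\omega_n(z)=\sum_{x\in f^{-n}(z)}\frac{\rho(x)^2}{|(f^n)'(x)|^2},
\qquad\text{so that}\qquad
\int_M\omega_n=\area(f^{-n}(M))\le\area(M).
\]
Here integrals refer to Lebesgue measure and $\area$ is hyperbolic area. Let $D$ be a disc with center $z_0$ and $2D\subset M$. For a vertex $x\in f^{-m}(z_0)$ of $T_{z_0}$, let $\varphi_x\colon2D\to M$ be the branch of $f^{-m}$ with $\varphi_x(z_0)=x$, and put
\[
\alpha_x=\sup_D\,(\rho\circ\varphi_x)^2|\varphi_x'|^2 .
\]

\begin{lemma}[Inverse branches]\label{lem:branches}
\leavevmode
\begin{enumerate}
\item There is a constant $C_D$ with $\alpha_x\le C_D\area(\varphi_x(D))$ for all $x$. Hence the sum of the $\alpha_x$ over any level is at most $C_D\area(M)$, and $\omega_n$ is continuous and positive.
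\item If $\pi_1(M,z_0)$ is not cyclic, then $\max\{\alpha_x: x\in f^{-m}(z_0)\}\to0$ as $m\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $\varphi_x$ to a univalent map from $2D$ to the universal cover $\D$, sending $z_0$ to $0$. By the Schwarz lemma the lift maps $D$ into $\frac12\D$, where the hyperbolic and Euclidean metrics are comparable. The Koebe distortion theorem gives the inequality in (1). The rest of (1) follows because the sets $\varphi_x(D)$ of one level are disjoint.

Suppose that (2) fails, and take branches $\varphi_k$ of levels $m_k\to\infty$ whose numbers $\alpha$ are bounded below. By (1) and finiteness of the area, some point lies in infinitely many of the sets $\varphi_k(D)$. So a subsequence converges to a map $\varphi\colon 2D\to\Omega$, which is non-constant and hence univalent. Then some disc $U$ lies in $\varphi_k(D)$ for all large $k$, and $f^{m_k}\to\varphi^{-1}$ on $U$.

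All forward images of $U$ lie in $M$, so $U\subset F(f)$ by Montel's theorem. The sets $f^{m_k}(U)$ overlap for large $k$, so they lie in a periodic Fatou component $V$. It is a rotation domain, since the limit function is not constant. As $\partial V\subset\PP$, the component of $M$ containing $D$ lies in $V$. The open set $M\cap V$ is backward invariant under an irrational rotation, so it is a union of invariant curves, possibly with the center. Its components therefore have cyclic fundamental group.
\end{proof}

Cover a loop in $M$ by finitely many discs $D$ with $2D\subset M$. Part (1) shows that the hyperbolic lengths of its lifts under $f$ are square summable. In particular, only finitely many of them exceed a given positive number.

\begin{lemma}\label{lem:extended}
Suppose that there are $\delta>0$ and $k$ such that every $\Lambda_z(\delta)$ is solvable of derived length at most $k$. Then the kernel of $\Mon_t^+\to\Mon_t$ is solvable for every $t\in M$.
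\end{lemma}

\begin{proof}
Let $g$ lie in the $(k+1)$-st derived subgroup of $\ker(G_t\to\Mon_t)$. There are finitely many loops $\gamma_i$ acting trivially on $f^{-1}(t)$, and finitely many products $c_j$ of commutators of words in the $\gamma_i$, such that $g$ lies in the $k$-th derived subgroup of the group generated by the $c_j$.

For all but finitely many $x\in f^{-1}(t)$, the lifts of the $c_j$ at $x$ are shorter than $\delta$, and the lifts of the $\gamma_i$ are so short that they generate a cyclic subgroup of $\pi_1(\Omega,x)$, by the Margulis lemma. The lifts of the $c_j$ are then null-homotopic in $\Omega$, so they represent elements of $\Lambda_x(\delta)$. Thus $g$ acts trivially on $T_x$, and $g\in R_t$.
\end{proof}

\section{Fields and their push-forwards}

An orthogonal representation of a countable group $G$ is \emph{tempered} if its complexification is weakly contained in the regular representation. We use the following standard facts; see \cite[Appendices~E--G]{BHV}.
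\begin{enumerate}
\item[(T1)] If $G$ acts on a set $I$ with amenable stabilizers, then $\ell^2(I)$ is tempered.
\item[(T2)] Temperedness is preserved by restriction to subgroups, direct sums and finite outer tensor products. It can be tested on finitely generated subgroups.
\item[(T3)] If $R$ is normal in $G$, the quotient $G/R$ is amenable and $\pi|_R$ is tempered, then $\pi$ is tempered. Indeed, $\pi$ is weakly contained in $\pi\otimes\ell^2(G/R)=\operatorname{Ind}_R^G(\pi|_R)$.
\item[(T4)] If a tempered representation has almost invariant vectors, then $G$ is amenable.
\end{enumerate}

\begin{definition}[Field]
A \emph{flat bundle} over $M$ is a family of Hilbert spaces $(\HH_z)_{z\in M}$ with orthogonal parallel transport along homotopy classes of paths. It is \emph{tempered} if, for every $z$, the representation of $\pi_1(M,z)$ on $\HH_z$ factors through a tempered representation of $G_z$. Over a simply connected set we identify all fibers by parallel transport.

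A \emph{field} is a $C^1$ section $\xi$ of a tempered flat bundle such that $\|\xi\|=1$ and $\|\nabla\xi\|^2\le C\omega_n$ on $M$, for some $C$ and $n$. Its \emph{energy} is
\[
E(\xi)=\int_M\|\nabla\xi\|^2<\infty .
\]
\end{definition}

\begin{lemma}[Existence of fields]\label{lem:exist}
If there is $\delta>0$ such that every $\Lambda_z(\delta)$ is amenable, then there is a field on $M$.
\end{lemma}

\begin{proof}
We work on one component $M_0$ of $M$, with constants depending only on $\delta$. Let $\Phi=\pi_1(M_0,t)$ and $\Phi_0=\ker(\Phi\to G_t)$. Let $\D/\Gamma$ be the component of $\Omega$ containing $M_0$. The inclusion lifts to a map $\iota\colon\widetilde M_0\to\D$ of universal covers, equivariant for a homomorphism $\Phi\to\Gamma$.

Put $r=\delta/2$. Lifting a sufficiently fine partition of $\D/\Gamma$, we obtain a locally finite $\Gamma$-invariant partition of $\D$ into Borel sets of hyperbolic diameter less than $r/8$. Choose a point $c$ in each piece, equivariantly, and let $m_c$ be the area of the piece.

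The group $\Phi$ acts on the pairs $(c,U)$, where $U$ is a component of the preimage under $\iota$ of the $r$-ball about $c$. An element fixing $(c,U)$ has trivial image in $\Gamma$ and is represented by the projection of a path in $U$. So, up to a change of base point, the image of the stabilizer in $G_t$ lies in some $\Lambda_z(\delta)$. Let $I$ be the set of $\Phi_0$-orbits of pairs. By (T1), $\ell^2(I)$ is a tempered representation of $G_t$.

Choose a smooth $\theta\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,r/2]$ and to $0$ on $[3r/4,\infty)$. Define an equivariant map $\eta\colon\widetilde M_0\to\ell^2(I)$ by
\[
\eta(y)(i)=\Bigl(\sum_{(c,U)\in i,\ y\in U}m_c\,\theta\bigl(d(\iota y,c)\bigr)^2\Bigr)^{1/2}.
\]
Locally only finitely many terms occur. If $q_j\ge0$ are $C^1$ functions, then $(\sum q_j^2)^{1/2}$ is $C^1$, with gradient bounded by $(\sum|\nabla q_j|^2)^{1/2}$; here one uses that $\nabla q_j$ vanishes wherever $q_j$ does. So $\eta$ is $C^1$. If $A(s)$ is the area of a hyperbolic ball of radius $s$, then
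\[
\|\eta\|^2\ge A(r/4),\qquad \|\nabla\eta\|^2\le A(2r)\sup|\theta'|^2\,\rho^2 .
\]
Since $\rho^2=\omega_0$, the section defined by $\eta/\|\eta\|$ is a field.
\end{proof}

We recall infinite tensor products \cite{vN}. A countable family of unit vectors $\xi_x\in\HH_x$ determines a Hilbert space $\bigotimes_x(\HH_x,\xi_x)$. It is spanned by the vectors $\bigotimes_x\eta_x$ with $\|\eta_x\|=1$ and $\sum_x\|\eta_x-\xi_x\|^2<\infty$, and
\[
\Bigl\langle\bigotimes_x\eta_x,\bigotimes_x\eta'_x\Bigr\rangle=\prod_x\langle\eta_x,\eta'_x\rangle .
\]
Every such family $(\eta_x)$ determines the same space.

Let $\xi$ be a field with $\|\nabla\xi\|^2\le C\omega_n$, and let $D$ be a disc with center $z_0$ and $2D\subset M$. For a vertex $x$ of $T_{z_0}$, put $\xi_x=\xi\circ\varphi_x\colon D\to\HH_x$ and $s_x=\sup_D\|\nabla\xi_x\|^2$. By Lemma~\ref{lem:branches},
\begin{equation}\label{eq:s}
s_x\le C\sum_{y\in f^{-n}(x)}\alpha_y\le CC_D\int_{\varphi_x(D)}\omega_n .
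\end{equation}
In particular, the sums of the $s_x$ over the levels are uniformly bounded.

\begin{lemma}[Push-forward]\label{lem:push}
If $\xi$ is a field, then $(f_*\xi)(z)=\bigotimes_{x\in f^{-1}(z)}\xi(x)$ defines a field, and $E(f_*\xi)\le E(\xi)$.
\end{lemma}

\begin{proof}
The fiber at $z$ is $\bigotimes_{x\in f^{-1}(z)}(\HH_x,\xi(x))$. By \eqref{eq:s}, we have $\sum_x\|\xi_x(z)-\xi_x(z_0)\|^2<\infty$ for $z\in D$. So the tensor product of the parallel transports along the lifts of a path is defined, and we get a flat bundle.

On $D$ we have $f_*\xi=\bigotimes_x\xi_x$. This is the uniform limit of the products in which all but finitely many factors are frozen at $z_0$. Since $\partial_i\xi_x\perp\xi_x$, the terms in the Leibniz rule are pairwise orthogonal. As $\sum s_x<\infty$, the derivatives converge uniformly too. So $f_*\xi$ is $C^1$, and
\[
\|\nabla f_*\xi\|^2=\sum_x\|\nabla\xi_x\|^2=\sum_x\bigl(\|\nabla\xi\|^2\circ\varphi_x\bigr)|\varphi_x'|^2\le C\omega_{n+1}.
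\]
A change of variables gives $E(f_*\xi)=\int_{f^{-1}(M)}\|\nabla\xi\|^2\le E(\xi)$.

It remains to check temperedness. If a loop at $z$ acts trivially on $T_z$, then its lifts are loops acting trivially on the trees $T_x$. So the holonomy factors through $G_z$. The group $R_z$ embeds in $\bigoplus_xG_x$ and acts through the outer tensor product of the representations $\HH_x$. This is tempered by (T2). We now need (T3), and for this we assume, here and in the rest of this section, that \emph{all groups $\Mon_z^+$ are amenable}. Then the representation of $G_z$ is tempered.
\end{proof}

Thus Lemma~\ref{lem:push} and the next lemma are asserted under the standing assumption that all $\Mon_z^+$ are amenable.

\begin{lemma}[Gaussian approximation]\label{lem:gauss}
Let $\xi$ be a field. Let $D$ be a disc with center $z_0$ such that $2D\subset M$ and $\pi_1(M,z_0)$ is not cyclic. Put $\Xi_m=(f_*)^m\xi$ and $u_m(z)=\langle\Xi_m(z),\Xi_m(z_0)\rangle$ for $z\in D$. Then there are harmonic maps $b_m$ from $D$ to Hilbert spaces, with $b_m(z_0)=0$, such that as $m\to\infty$,
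\[
\|\nabla\Xi_m\|^2-\|\nabla b_m\|^2\to0\ \text{ in }C^0(D),\qquad
u_m-e^{-\|b_m\|^2/2}\to0\ \text{ in }C^1(D).
\]
\end{lemma}

\begin{proof}
Let $x$ range over $f^{-m}(z_0)$. Put $h_x=\xi_x-\xi_x(z_0)$ and $h=(h_x)_x\colon D\to\bigoplus_x\HH_x$. Iterating the formulas above, we get
\begin{equation}\label{eq:product}
\|\nabla\Xi_m\|^2=\|\nabla h\|^2,\qquad u_m=\prod_x\bigl(1-\tfrac12\|h_x\|^2\bigr).
\end{equation}
By \eqref{eq:s}, $h$ is bounded in $C^1(D)$, uniformly in $m$.

Let $\varepsilon>0$, and choose a compact set $K\subset M$ with $CC_D\int_{M\setminus K}\omega_n<\varepsilon$. Call $x$ \emph{inner} if $\varphi_x(D)$ meets $K$. By \eqref{eq:s}, the sum of the $s_x$ over the other $x$ is less than $\varepsilon$. Define
\[
b_x(z)=d\xi(x)\bigl[\varphi_x(z)-x\bigr]
\]
for inner $x$, and $b_x=0$ otherwise. Each $b_x$ is harmonic, being a real linear image of a holomorphic function.

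By Lemma~\ref{lem:branches}, for large $m$ the sets $\varphi_x(D)$ with $x$ inner lie in a fixed compact subset of $M$. Moreover, over the inner $x$, the sum of the numbers $\sup_D|\varphi'_x|^2$ stays bounded and their maximum tends to $0$. Uniform continuity of $d\xi$ on compact sets gives $\|\nabla h_x-\nabla b_x\|\le o(1)|\varphi_x'|$, uniformly for inner $x$. So the harmonic map $b=(b_x)_x$ satisfies
\[
\limsup_{m\to\infty}\,\sup_D\|\nabla h-\nabla b\|^2\le\varepsilon,
\qquad\text{and also}\qquad
\limsup_{m\to\infty}\,\max_xs_x\le\varepsilon .
\]
Letting $\varepsilon$ tend to $0$ slowly with $m$, we obtain $b_m$ with $h-b_m\to0$ in $C^1(D)$, and we see that $\max_xs_x\to0$.

The first claim now follows from \eqref{eq:product}. The function $\|h_x\|^2$ has $C^1$-norm $O(s_x)$. Expanding the logarithm in \eqref{eq:product} shows that $\log u_m+\frac12\|h\|^2$ has $C^1$-norm $O(\sum_xs_x^2)$, which tends to $0$. This gives the second claim.
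\end{proof}

\section{Minimizing the energy}

\begin{theorem}\label{thm:core}
Let $(M,\Omega)$ be a finite area pair and $\delta>0$. Suppose that $\Mon_z^+(M)$ and $\Lambda_z(\delta)$ are amenable for all $z\in M$. Then $G_t(M)$ is amenable for all $t\in M$.
\end{theorem}

\begin{proof}
We may assume that $\pi_1(M,t)$ is not cyclic. Fix finitely many loops at $t$. Cover them by finitely many discs $\frac12D$, where $2D$ lies in the component of $M$ containing $t$.

By Lemma~\ref{lem:exist}, the infimum $E_*$ of the energies of all fields is finite. Choose fields $\xi_j$ with $E(\xi_j)\to E_*$. Put $\Xi_j=(f_*)^{m_j}\xi_j$, with $m_j$ so large that both errors in Lemma~\ref{lem:gauss} are less than $1/j$ on each of the chosen discs. By Lemma~\ref{lem:push}, $E(\Xi_j)\to E_*$.

Fix one of the discs $D$, with center $z_0$. Let $u_j$ and $b_j$ be as in Lemma~\ref{lem:gauss}, and put $U_j=e^{-\|b_j\|^2/2}$. We claim that $u_j\to1$ uniformly on $\frac12D$.

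Choose a smooth $\chi\colon D\to[0,1]$ with compact support that equals $1$ on $\frac12D$. For $0<s<\frac12$ put $\eta=\Xi_j+s\chi\,\Xi_j(z_0)$. Then $\eta/\|\eta\|$ is a field in the same bundle as $\Xi_j$, and
\begin{align*}
\|\eta\|^2&=1+2s\chi u_j+s^2\chi^2,\\
\|\nabla\eta\|^2&=\|\nabla\Xi_j\|^2+2s\nabla\chi\cdot\nabla u_j+s^2|\nabla\chi|^2 .
\end{align*}
Since $\|\nabla(\eta/\|\eta\|)\|\le\|\nabla\eta\|/\|\eta\|$, we obtain
\[
E_*\le E(\Xi_j)+2sI_j+C's^2,\qquad
I_j=\int_D\bigl(\nabla\chi\cdot\nabla u_j-\chi u_j\|\nabla\Xi_j\|^2\bigr),
\]
with $C'$ independent of $j$ and $s$. Letting $j\to\infty$ and then $s\to0$ gives $\liminf I_j\ge0$.

On the other hand, $b_j$ is harmonic, so $\Delta\log U_j=-\|\nabla b_j\|^2$. Therefore
\[
\Delta U_j+U_j\|\nabla b_j\|^2=\frac{|\nabla U_j|^2}{U_j}\ge|\nabla U_j|^2 .
\]
The energies are bounded, so replacing $u_j$ by $U_j$ and $\|\nabla\Xi_j\|^2$ by $\|\nabla b_j\|^2$ changes $I_j$ by $o(1)$. Integration by parts then gives
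\[
I_j\le-\int_D\chi|\nabla U_j|^2+o(1).
\]
Hence $\nabla U_j\to0$ in $L^2(\frac12D)$.

The functions $\|\nabla b_j\|^2$ are subharmonic and have bounded integrals over $D$, so they are uniformly bounded on $\frac12D$. Since $|\nabla U_j|\le\|\nabla b_j\|$, the $U_j$ are uniformly Lipschitz there. Every subsequential limit is constant, and $U_j(z_0)=1$. This proves the claim.

The claim says that the oscillation of $\Xi_j$ on $\frac12D$ tends to $0$. Each of our loops is a concatenation of finitely many paths that lie in such half discs. So its holonomy moves the unit vector $\Xi_j(t)$ by a distance tending to $0$. As the finite set of loops was arbitrary, a direct sum of tempered representations of $G_t(M)$ has almost invariant vectors. By (T2) and (T4), the group is amenable.
\end{proof}

\section{Non-recurrent maps}

Conditions (N1) and (N2) below are the definition of a strongly non-recurrent singular value from \cite[Section~2]{RvS}, in the case of an isolated singular value.

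\begin{definition}[Strong non-recurrence]\label{def:nr}
The map $f$ is \emph{strongly non-recurrent} if the following hold. The set $\Sing\cap J(f)$ is finite. The set $\Sing\cap F(f)$ is compact, and its forward orbit meets no wandering domain and no Baker domain. Every $v\in\Sing\cap J(f)$, other than $\infty$ if $f$ is transcendental, has a disc neighborhood $B_v$ with $B_v\cap\Sing=\{v\}$ such that
\begin{enumerate}
\item[(N1)] $f$ is injective on each component of $f^{-1}(B_v)$ that meets the orbit $\{f^n(v):n\ge0\}$;
\item[(N2)] the degrees of $f$ on the components of $f^{-1}(B_v)$ that meet $\PP$ are finite and bounded.
\end{enumerate}
\end{definition}

\begin{example}
We check the cases listed in the introduction. If $\Sing$ is finite, only (N1) and (N2) are at issue.

Suppose that $\PP\cap\C$ is bounded or that $f$ is rational. If $Q$ is a compact subset of the domain of $f$ and $B_v$ is small, then every component of $f^{-1}(B_v)$ that meets $Q$ contains a point of the finite set $f^{-1}(v)\cap Q$. Taking for $Q$ the part of $\PP$ in the domain of $f$ gives (N2). Taking the closure of the orbit of $v$ in the domain shows that (N1) can only fail if a critical point over $v$ is recurrent.

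Suppose that $\PP\cap\C$ is discrete. Then it is a finite union of orbits, and so contains only finitely many preimages of $v$. A preimage of $v$ on the orbit of $v$ is a periodic point in $J(f)$, so it is not critical. Thus (N1) and (N2) hold once $B_v\cap\PP=\{v\}$.

For $\lambda e^z$ with $0$ non-recurrent, the preimage of a small disc about $0$ is a half-plane that misses $\PP$.

Finally, if $f$ is transcendental and $\Sing\cap\C$ is a compact subset of the attracting and parabolic basins, then there is no singular value for which (N1) and (N2) must be checked.
\end{example}

For the next two lemmas let $f$ be strongly non-recurrent, and let $k$ be the cardinality of $\Sing\cap J(f)$. If $f$ is rational, conjugate it so that $\infty$ is a repelling periodic point.

Let $Z_F$ be the closure of the forward orbit of $\Sing\cap F(f)$. The set $\Sing\cap F(f)$ meets only finitely many Fatou components. So $Z_F\cap J(f)$ consists of finitely many parabolic cycles, which $Z_F$ approaches tangentially to the attracting directions. For a finite set $Z$ consisting of $\infty$ and of repelling cycles, and forward invariant, put
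\[
\Omega=\hat\C\setminus(Z\cup Z_F).
\]
Then $f^{-1}(\Omega)\subset\Omega\subset\C$. A round disc $D$ is \emph{good} if $2D\subset\Omega$.

The diameter bound in the next proof is the version of Ma\~n\'e's theorem \cite{Mane} due to Shishikura and Tan Lei \cite{ST}, as adapted to transcendental maps in \cite[Section~2]{RvS}. We repeat their argument because we also need the pullbacks that leave $\PP$.

\begin{lemma}[Good discs]\label{lem:mane}
The set $Z$ can be chosen so that the local groups of every good disc are solvable of derived length at most $k$.
\end{lemma}

\begin{proof}
Let $d\ge1$ be a common bound in (N2), and put $N=d^k$. Under a Blaschke product of degree at most $N$, the preimage of $\frac12\D$ is covered by $N$ hyperbolic discs whose radius depends only on $N$. So each of its components has hyperbolic diameter at most some $C_0=C_0(N)$. Let $N_0$ be such that $\D$ is covered by $N_0$ discs of radius $\frac14$ with centers in $\D$, and put $C_1=NN_0C_0$.

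Choose $Z$ with at least three points, including repelling periodic points very close to each point of $\Sing\cap J(f)$. Then for every $v\in\Sing\cap\Omega$, the closed ball of radius $2C_1$ about $v$ in the metric of $\Omega$ lies in $B_v$.

A \emph{chain} is a sequence $D_0,\dots,D_n$ in which $D_0$ is a good disc and $D_{i+1}$ is a component of $f^{-1}(D_i)$. We prove the following by induction on $n$, for all chains.
\begin{enumerate}
\item[(i)] All $D_i$ are simply connected. Each map $D_{i+1}\to D_i$ is either conformal or a \emph{$v$-step}: a non-trivial cyclic covering, finite or infinite, branched only over one point $v\in\Sing\cap\Omega$. For each $v$ there is at most one $v$-step.
\item[(ii)] If $D_n$ meets $\PP$, then $\diam_\Omega D_n\le C_1$.
\end{enumerate}
Both are clear for $n=0$.

For (i), let $i<n$. If $D_i$ contains no singular value, the step is conformal. If it contains $v\in\Sing$, then $D_i\subset B_v$ by the induction hypothesis. So the step is conformal or a $v$-step, and $D_{i+1}$ is simply connected. If there were $v$-steps at $i<j$, then $v\in D_j$ and $f^{j-i-1}(v)\in D_{i+1}$, contrary to (N1).

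For (ii), suppose that $D_n$, and hence every $D_i$, meets $\PP$. Let $D'_0,\dots,D'_n$ be any chain with $D'_n\cap D_n\ne\emptyset$. At a $v$-step $D'_{i+1}\to D'_i$, the sets $D_i$ and $D'_i$ intersect and have diameter at most $C_1$, so both lie in $B_v$. Then $D'_{i+1}$ lies in the same component of $f^{-1}(B_v)$ as $D_{i+1}$, and by (N2) the step has degree at most $d$. So $f^n\colon D'_n\to D'_0$ is proper of degree at most $N$. This applies in particular to the chain $(D_i)$ itself.

Cover $D_0$ by $N_0$ discs $V$ of a quarter of its radius with centers in $D_0$. Each $2V$ is good. Since $V\cap D_0$ is connected, at most $N$ components of $f^{-n}(V)$ meet $D_n$. By the degree bound for $2V$, each has diameter at most $C_0$ in $\Omega$. As $D_n$ is connected, (ii) follows.

Now let $H=\pi_1(D_0\setminus\PP,x_0)$, and let $x_0,\dots,x_n$ be a backward orbit, with chain $D_i\ni x_i$. Let $H_i$ be the stabilizer of the vertex $x_i$ in $H$. At a conformal step $H_{i+1}=H_i$. At a $v$-step $H_{i+1}\supset[H_i,H_i]$, because loops with winding number zero about $v$ lift to loops. By (i), the $k$-th derived subgroup of $H$ fixes $x_n$.
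\end{proof}

\begin{lemma}\label{lem:pair}
Let $\Omega$ be as in Lemma~\ref{lem:mane}, let $O$ be an open set with compact closure in $\Omega\setminus\PP$, and put $M=\bigcup_{n\ge0}f^{-n}(O)$. Then $(M,\Omega)$ is a finite area pair. Moreover, for some $\delta>0$, every $\Lambda_z(\delta)$ is solvable of derived length at most $k$.
\end{lemma}

\begin{proof}
Clearly $M$ is admissible and lies in $\Omega$. By equicontinuity, each point of $\PP\cap F(f)$ has a neighborhood whose forward images miss $O$. So $\overline M\setminus\Omega$ is contained in the finite set $Z\cup(Z_F\cap J(f))$.

Outside any neighborhood of this finite set, $M$ is relatively compact in $\Omega$. There the area is finite, and for small $\delta$ the $\delta$-balls lie in good discs, so Lemma~\ref{lem:mane} applies. It remains to treat the two kinds of exceptional points.

\emph{Parabolic points.} Let $p\in Z_F\cap J(f)$. Choose an iterate
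\[
g(z)=z+a(z-p)^{q+1}+\cdots,\qquad a\ne0 .
\]
The function $\zeta=-1/(qa(z-p)^q)$ satisfies $\zeta\circ g=\zeta+1+O(|\zeta|^{-1/q})$. Fix a disc $B$ about $p$ so small that the error term is at most $\frac12$ on $B$, and that $O$ misses the images of $B$ under all iterates of $f$ up to $g$.

The $g$-orbit of a point $z\in M\cap B$ must leave $B$, say for the first time after $n$ steps. At that time $\zeta$ is bounded, and $j$ steps earlier $\re\zeta\le O(1)-j/2$. Summing the errors gives $\zeta(z)=-n+O(n^{1-1/(2q)})$. Thus $\arg(z-p)$ is within $O(|z-p|^{1/2})$ of a repelling direction.

It follows that $\dist(z,\partial\Omega)$ is comparable to $|z-p|$ for $z\in M$ near $p$. Hence $\rho(z)=O(1/|z-p|)$ there, and the area of this part of $M$ is $O(\int_0^1r^{-1/2}\,dr)<\infty$.

The set $Z_F$ contains a $g$-orbit $p_j\to p$ with $|p_{j+1}-p|/|p_j-p|\to1$. Comparing $\Omega$ with $\C\setminus\{p,p_j\}$ for suitable $j$ shows that $\rho(w)|w-p|$ is bounded below for all $w\in\Omega$ near $p$. So the $\delta$-ball about a point $z\in M$ near $p$ has Euclidean diameter $O(\delta|z-p|)$. For small $\delta$ it lies in a good disc.

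\emph{Points of $Z$.} These are punctures of $\Omega$, so they have neighborhoods of finite area. Choose disjoint Jordan neighborhoods $U_c$ of the points $c\in Z$ that meet $Z\cup Z_F\cup\Sing$ only in $c$. Using linearizing coordinates, arrange that for periodic $c$ the component of $f^{-1}(U_{f(c)})$ containing $c$ lies in $U_c$. Every component of $f^{-1}(U_c)$ is then simply connected, and is contained either in some $U_{c'}$ or in $\Omega$.

Let $z\in M$ be so close to $c$ that the ball of radius $1$ about $z$ lies in $U_c\setminus\{c\}$. Parametrizing the corresponding ball in the universal cover gives a holomorphic map $h_0\colon\D\to U_c\setminus\{c\}$ with $h_0(0)=z$. For small $\delta$, every element of $\Lambda_z(\delta)$ is represented by $h_0\circ\sigma$, where $\sigma$ is a loop at $0$ in $\frac1{20}\D$.

Along a backward orbit $z=x_0,x_1,\dots$, lift $h_0$ successively to maps $h_i$ with $h_i(0)=x_i$ and $f\circ h_{i+1}=h_i$. This is possible as long as $h_i(\D)$ lies in some $U_{c'}\setminus\{c'\}$. The loops $h_0\circ\sigma$ lift to the loops $h_i\circ\sigma$, so they fix $x_i$. If the process stops at $i$, then $h_i(\D)$ lies in a simply connected subdomain of $\Omega$. By the Schwarz lemma and the Koebe theorems, $h_i(\frac1{20}\D)$ lies in a good disc. By Lemma~\ref{lem:mane}, the $k$-th derived subgroup of $\Lambda_z(\delta)$ acts trivially on $T_{x_i}$. So this subgroup fixes every vertex of $T_z$.
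\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Monodromy groups are quotients of iterated monodromy groups, which gives one implication. Suppose that the monodromy groups are amenable. It suffices to show that finitely many loops in $\hat\C\setminus\PP$ with a common base point generate an amenable subgroup. By Lemma~\ref{lem:extended} and Theorem~\ref{thm:core}, it is enough to find a finite area pair such that $M$ contains the loops and the groups $\Lambda_z(\delta)$ are solvable of bounded derived length.

In case (a), move the loops and the base point off the finite set $Z$, and apply Lemma~\ref{lem:pair} to a small neighborhood $O$ of the loops.

In case (b), the loops avoid a closed forward invariant set $Q\supset\PP$ with finitely many components. We may assume that $\infty\in Q$, after a conjugation if $f$ is rational. We may also assume that $Q$ has at least three points, since otherwise the loops generate a cyclic group. Let $M=\hat\C\setminus Q$, and let $\Omega$ be the complement of $\infty$ and two more points of $Q$. This is a finite area pair.

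Every point of the sphere has a disc neighborhood $V$ such that either $V\cap Q$ has at most one point, or $Q\cup(\hat\C\setminus V)$ is connected. In both cases the components of $V\setminus Q$ have cyclic fundamental group. The spherical metric is bounded by a constant multiple of the metric of $\Omega$. So, for small $\delta$, every $\delta$-ball lies in one of these discs, and all $\Lambda_z(\delta)$ are cyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The conditions are necessary, because they concern quotients and subgroups of iterated monodromy groups.

For the converse we may assume, as above, that $\PP$ contains $\infty$ and two more points. Let $\Omega$ be the complement of these three points and $M=\hat\C\setminus\PP$. The sphere is covered by finitely many open sets with amenable local groups, and for small $\delta$ every $\delta$-ball lies in one of them. So Theorem~\ref{thm:core} applies.

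If $f$ is rational, then $\Mon_t^+=\Mon_t$. Suppose that $f$ is transcendental and $\PP\cap\C$ is bounded. The lifts of a given loop have lengths tending to $0$ and starting points tending to $\infty$. So all but finitely many of them lie in a punctured disc about $\infty$ that misses $\PP$. Its fundamental group is abelian, and hence so is the kernel of $\Mon_t^+\to\Mon_t$.
\end{proof}

\appendix
\section{Entire maps with free subgroups in the iterated monodromy group}

Here we prove Theorem~\ref{thm:free}. A non-trivial word in a free group stops lifting to a closed path after a suitable sequence of cyclic coverings, as in Magnus's classical rewriting method. We realize such sequences, for one word after another, by perturbing the singular orbit.

We treat the two families together. The parameter $\lambda$ ranges over a small disc $\Delta$ about $\lambda_0$, and $k$ ranges over $\{1,2,3\}$.

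\smallskip
\emph{(E)} Let $f_\lambda(z)=\lambda e^z$, $\lambda_0=2\pi i$, $v=0$, $c=\infty$ and $W=\C\setminus[0,\infty)$. Put $L_\lambda(z)=\log z-\log\lambda+2\pi i$, with arguments in $(0,2\pi)$. This maps $W$ into the strip $\pi<\im z<4\pi$, and it contracts the half-plane $\Pi=\{\im z\ge\pi\}$ by the factor $1/\pi$. Let $\beta=\beta(\lambda)$ be its fixed point, so $\beta(\lambda_0)=2\pi i$. Put
\[
a_k=\beta+2\pi i(k+1),\qquad H_\lambda=\{\infty\}\cup\bigcap_{j\ge0}L_\lambda^j(\Pi).
\]

\emph{(S)} Let $f_\lambda(z)=\lambda\sin z$, $\lambda_0=\pi$, $v=\lambda$, $c=\pi/2$ and $W=\{|\re z|<3\}$. Put $L_\lambda(z)=\arcsin(z/\lambda)$. This maps $W$ into $\{|\re z|<\pi/2\}$, so it contracts the hyperbolic metric of $W$ uniformly. It fixes $\beta=0$. Let $a_k$ be the solution of $f_\lambda(a_k)=(k+1)\pi$ near $\pi/2+i\operatorname{arcosh}(k+1)$, and put
\[
H_\lambda=\{0\}\cup\{L_\lambda^j(c):j\ge0\}.
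\]

In both cases $f_\lambda\circ L_\lambda=\mathrm{id}$, and $L_\lambda^j\to\beta$ locally uniformly on $\Delta\times W$. We have $f_{\lambda_0}(v)=\beta$. The points $a_k\in W$ depend holomorphically on $\lambda$, and their orbits reach $\beta$ without meeting a critical point. A path in a small punctured disc about $v$ has a lift close to $c$. This lift lies in a left half-plane or a small disc contained in $W$, and it is not closed if the path is a Jordan curve around $v$.

\begin{lemma}\label{lem:setup}
\leavevmode
\begin{enumerate}
\item The set $H_\lambda$ is compact and nowhere dense, contains $\beta$ and $c$, and has connected complement.
\item Let $\lambda_j\to\lambda$. Suppose that $y_j\in H_{\lambda_j}$, or that $y_j=L_{\lambda_j}^{n_j}(z_j)$ with $n_j\ge0$ and $W\ni z_j\to c$. Then every accumulation point of $(y_j)$ lies in $H_\lambda$.
\item For each $p\ge0$, the function $\lambda\mapsto f_\lambda^p(v)-\beta$ is not identically zero.
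\end{enumerate}
\end{lemma}

\begin{proof}
In case (S), (1) and (2) follow from the convergence $L^j_\lambda\to0$.

In case (E), $H_\lambda$ is a nested intersection of closed Jordan discs, so its complement is connected. On $H_\lambda\cap\C$ the map $f_\lambda^j$ is injective, has derivative of modulus at least $\pi^j$, and takes values in a fixed strip. By the Koebe theorem, $H_\lambda$ contains no disc. For (2), suppose that $y_j\to y\in\C$. In the second alternative this forces $n_j\to\infty$. In either case, for every $i$ we have $y_j\in L^i_{\lambda_j}(\Pi)$ for large $j$, and so $y\in L^i_\lambda(\Pi)$.

If (3) failed, then $f_\lambda^{p+1}(v)=f_\lambda^p(v)$ would hold for all $\lambda\in\C$. But for $\lambda=1$ the orbit of $v$ is strictly monotone.
\end{proof}

The \emph{full orbit} of $z\in W$ is $\{f_\lambda^j(z),L_\lambda^j(z):j\ge0\}$. Let $X(\lambda)$ be the union of $H_\lambda$, the forward orbit of $v$, and the full orbits of the $a_k$. In case (S), add the negatives of these points. If the orbit of $v$ reaches $\beta$, then $X(\lambda)\setminus H_\lambda$ accumulates only at $\beta$. So $X(\lambda)$ is then compact and nowhere dense, with connected complement.

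In case (S) the set $X(\lambda_0)$ is countable, and in case (E) it meets $\{\im z>4\pi\}$ only in the $a_k$. So we can choose Jordan domains $A_k\ni a_k$ whose closures lie in $W$ and meet pairwise only in one point $t$, and whose boundary loops $g_k$ avoid $X(\lambda_0)$. Let $K$ be the union of these loops. Shrink $\Delta$ so that $a_k\in A_k$ for all $\lambda\in\Delta$.

An \emph{obstacle} is a connected open set $O\subset\hat\C$ containing $K$. In case (S) we also require $O=-O$ and $\infty\in O$. A parameter $\lambda$ \emph{avoids} $O$ if the orbit of $v$ reaches $\beta$ without meeting a critical point, and $X(\lambda)\cap\overline O=\emptyset$.

A non-empty word in the letters $g_k^{\pm1}$ is \emph{alternating} if consecutive letters have different indices. A lift of a word under $f_\lambda^n$ is a sequence of \emph{edges}, namely lifts of letters. By the argument principle, a closed edge bounds a Jordan domain that $f_\lambda^n$ maps conformally onto some $A_k$. We call the preimage of $a_k$ in this domain the \emph{center} of the edge.

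\begin{lemma}\label{lem:edge}
If $\lambda$ avoids an obstacle, then every closed lift of an alternating word contains a closed edge.
\end{lemma}

\begin{proof}
Otherwise a shortest closed sequence of consecutive edges is a Jordan curve containing edges with two different indices. Let $V$ be its interior. Then $f_\lambda^n(V)$ is a bounded domain with boundary in $K$, so it lies in a single $A_k$. Thus all edges of the curve have index $k$, a contradiction.
\end{proof}

\begin{lemma}[Opening a word]\label{lem:open}
Suppose that $\lambda_*$ avoids $O$, and let $w$ be alternating. Then arbitrarily close to $\lambda_*$ there is a parameter $\lambda$ avoiding $O$ such that $w$ has a non-closed lift under an iterate of $f_\lambda$.
\end{lemma}

\begin{proof}
Call a lift of $w$ \emph{clear} if it lies in $W$, together with the domains bounded by its closed edges, and the full orbits of all its centers miss $\overline O$. The word $w$ itself is a clear lift, with $n=0$. Given a closed clear lift $\gamma$ under $f_{\lambda_*}^n$, we will find an arbitrarily close parameter that avoids $O$ and has a clear lift with fewer closed edges, counted along the word. By Lemma~\ref{lem:edge}, finitely many repetitions produce a non-closed lift.

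By the implicit function theorem, $\gamma$ persists for $\lambda$ near $\lambda_*$, with the same edges closed, and its centers move holomorphically. Their forward orbits reach $\beta$ in a fixed number of steps, and their $L_\lambda$-orbits converge to $\beta$ uniformly. So $\gamma$ remains clear. For the same reason and by Lemma~\ref{lem:setup}(2), the full orbits of the $a_k$ and the set $H_\lambda$ still miss $\overline O$.

Let $z(\lambda)$ be the center of one closed edge, and choose $p$ such that $f^p_{\lambda}(v)=\beta$ at $\lambda=\lambda_*$. By Lemma~\ref{lem:setup}(3) and Hurwitz's theorem, for large $N$ the equation
\[
f_\lambda^p(v)=L_\lambda^N(z(\lambda))
\]
has solutions $\lambda_N\to\lambda_*$. Take $\lambda=\lambda_N$ with $N$ large. The orbit of $v$ stays close to the old orbit for $p$ steps, and then runs along the full orbit of $z(\lambda)$ to $\beta$. It meets no critical point, because $L_\lambda$ is an inverse branch and $f_\lambda^n$ is conformal at $z(\lambda)$. So $\lambda$ avoids $O$.

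Let $\psi$ be the local inverse of $f_\lambda^p$ that sends $f_\lambda^p(v)$ to $v$. It is defined on a neighborhood of $\beta(\lambda_*)$ that does not depend on $N$. So $\varphi=\psi\circ L_\lambda^N$ is univalent near the union of $\gamma$ and the domains bounded by its closed edges. It maps this set into an arbitrarily small neighborhood of $v$, and $\varphi(z(\lambda))=v$. Let $\gamma'$ be a lift of $\varphi\circ\gamma$ under $f_\lambda$ close to $c$. It is a lift of $w$, and it lies in $W$ together with the domains bounded by its closed edges.

Non-closed edges of $\gamma$ give non-closed edges of $\gamma'$. So does the edge with center $z(\lambda)$. Hence $\gamma'$ has fewer closed edges.

Finally, let $z'$ be a center of $\gamma'$. Then $f_\lambda(z')=\varphi(z'')$ for a center $z''$ of $\gamma$. So the forward orbit of $f_\lambda(z')$ stays close to the old orbit of $v$ for $p$ steps and then joins the full orbit of $z''$. It therefore misses $\overline O$. Since $z'\to c$ as $N\to\infty$, Lemma~\ref{lem:setup}(2) shows that for large $N$ the points $L_\lambda^j(z')$, $j\ge0$, miss $\overline O$ too. Thus $\gamma'$ is clear.
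\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Enumerate the alternating words as $w_1,w_2,\dots$. We construct increasing obstacles $O_j$ and nested closed discs $\Delta_j\subset\Delta$ with centers $\lambda_j$, such that $\lambda_j$ avoids $O_j$. Start with a closed disc $\Delta_0$ about $\lambda_0$ and an obstacle $O_0$ that $\lambda_0$ avoids.

The complement of $X(\lambda_{j-1})$ is open, connected and dense. So $\lambda_{j-1}$ avoids an obstacle $O_j\supset O_{j-1}$ that is $1/j$-dense in the sphere. Lemma~\ref{lem:open} gives a parameter $\lambda_j$ in the interior of $\Delta_{j-1}$ that avoids $O_j$ and for which $w_j$ has a non-closed lift. Choose $\Delta_j\subset\Delta_{j-1}$ so small that, for all $\lambda\in\Delta_j$, this lift persists and is not closed, and the first $j$ points of the orbit of $v$ miss $\overline{O_j}$.

Let $\lambda\in\bigcap_j\Delta_j$. The orbit of $v$ misses every $O_j$, and in case (S) so does the orbit of $-v$. So $\bigcup_jO_j\setminus\{\infty\}$ is a dense connected open subset of $\hat\C\setminus\PP$ containing $K$. Hence $\hat\C\setminus\PP$ is connected. In case (S), $\PP\cap\C$ is bounded because $\infty\in O_0$.

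By construction, every alternating word acts non-trivially on $T_t$. Put $x=g_1g_2$ and $y=g_3xg_3^{-1}$. After writing $y^m=g_3x^mg_3^{-1}$, every non-trivial reduced word in $x$ and $y$ becomes alternating. So $x$ and $y$ generate a free subgroup of rank two in the iterated monodromy group.
\end{proof}

\end{document}
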